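\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}\newcommand{\cG}{\mathcal G}
\newcommand{\bw}{\mathbf w}\newcommand{\be}{\mathbf e}
\newcommand{\e}{\varepsilon}\newcommand{\dd}{\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}
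\DeclareMathOperator{\Real}{Re}\DeclareMathOperator{\Imag}{Im}
\numberwithin{equation}{section}

\title{Global controllability of periodic nonlinear Schr\"odinger equations with arbitrarily weak bilinear controls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the defocusing Schr\"odinger equation on $\T^d$, $d=1,2$, with an arbitrary smooth potential, a nonlinearity of arbitrary odd degree, and two bilinear controls. For a generic pair of continuous control potentials, every $H^2$ state of unit mass can be steered uniformly close to every other one by controls whose amplitude and total energy are both arbitrarily small. For smooth initial states, the approximation holds in $H^s$ for all $s<2$. On the circle with zero potential, three more explicit control potentials give exact controllability between smooth states with arbitrarily small energy. The proof stores the mass in rapidly oscillating waves, which turn the bilinear controls into additive forces.
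\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

This paper deals with the controlled nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{E:0.1}
i\partial_t\psi=-\Delta\psi+V(x)\psi+\kappa|\psi|^{2p}\psi
+\big(u_1(t)Q_1(x)+u_2(t)Q_2(x)\big)\psi
\end{equation}
on $\T^d=\R^d/2\pi\Z^d$. Here $p\ge1$ is an integer, $V\in C^\infty(\T^d;\R)$, the real potentials $Q_1,Q_2$ are fixed, and $u=(u_1,u_2)$ is the control. We give the torus total measure one, write $\|\cdot\|_s$ for the norm of $H^s=H^s(\T^d;\C)$, and denote by $\bS$ the unit sphere of $L^2$, which is invariant under \eqref{E:0.1}.

Global controllability of this equation has recently been obtained with \emph{large} controls. Using $2d+1$ trigonometric potentials, Nersesyan \cite{N1} proved approximate controllability in Sobolev spaces between nowhere vanishing states. On the circle, global exact controllability results are established in \cite{N2,BDR}. All these proofs apply fields so strong that the nonlinearity has no time to act, and they give no bound on the amplitude.

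For the linear equation, strong fields are unnecessary. A basic theorem of quantum control \cite{CMSB,MS} says that, for generic potentials, controls bounded by any given $\delta>0$ suffice for global approximate controllability, provided that the time is free. We prove a nonlinear counterpart of this theorem. We bound both the amplitude and the total energy of the control, through the \emph{cost}
$$
\cC(u)=\|u\|_{L^\infty(0,T)}+\|u\|_{L^2(0,T)}.
$$

\begin{maintheorem}
Let $d\in\{1,2\}$, $p\ge1$, $\kappa>0$, and $V\in C^\infty(\T^d;\R)$. There is a dense $G_\delta$ set $\cG\subset C(\T^d;\R)^2$ such that the following holds for all $(Q_1,Q_2)\in\cG$ and $\e,\delta>0$.
\begin{itemize}
\item[(i)] For any $\psi_0\in H^2\cap\bS$ and any continuous $\psi_1\in\bS$, there are $T>0$, a control $u\in C_c^\infty((0,T);\R^2)$, and a solution $\psi$ of \eqref{E:0.1} on $[0,T]$ such that
$$
\cC(u)<\delta,\qquad \psi(0)=\psi_0,\qquad \|\psi(T)-\psi_1\|_{L^\infty}<\e.
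$$
\item[(ii)] If, in addition, $\psi_0\in H^{12}$ and $\psi_1\in H^s$ with $1<s<2$, then the last inequality can be replaced by $\|\psi(T)-\psi_1\|_s<\e$.
\end{itemize}
\end{maintheorem}

To our knowledge, this is the first global controllability result for a nonlinear Schr\"odinger equation with bounded bilinear controls. The same two potentials serve for all states, all accuracies, and all bounds $\delta$. The states may vanish, their energies are unrelated, and the nonlinearity is not small. For $d=p=1$, the sign of $\kappa$ is irrelevant; see Remark~\ref{R:A.1}.

Iterating (i), we see that every $\psi_0\in H^2\cap\bS$ has a dense trajectory in $\bS$ under a suitable control that tends to zero and is arbitrarily small in $(L^2\cap L^\infty)(\R_+)$. From (ii) we deduce, for $d=1$ and $V=0$, that five potentials suffice to connect any two smooth states of $\bS$ \emph{exactly} with a control of arbitrarily small $L^2(0,T)$ norm; see Theorem~\ref{T:4.3}.

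The theorem has limitations. The time cannot be prescribed, even in the linear case, since on a fixed interval a weak control has a small effect. The potentials are generic continuous functions and are not explicit. We do not know whether the result holds for the trigonometric potentials of \cite{N1}, or for the cubic equation on $\T^3$.

\subsection*{Previous work}

In finite dimension, a Lie rank condition gives controllability with small controls when the drift is recurrent \cite{Bon}. A linear Schr\"odinger flow with discrete spectrum is recurrent and isometric. Its controllability in large time has been proved by geometric methods \cite{CMSB,BCCS,MS} and by Lyapunov functions \cite{Ner09,Ner10}. The NLS flow is not isometric, and in the non-integrable case it is not known to be recurrent in the energy space. On $\T^2$, it can carry energy to arbitrarily high frequencies \cite{CKSTT}. The nonlinear results with small controls that we know are local, near a stationary state; see \cite{BL,BLT,N2,BDR}.

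The approach by large controls starts from the control of phases by Duca and Nersesyan \cite{DN}. It was combined with transport by Beauchard and Pozzoli \cite{BP} for linear equations, and then extended to logarithmic \cite{BCP} and polynomial \cite{N1,N2,BDR} nonlinearities.

Our proof is independent of that approach, but it borrows several known ideas. Damping followed by time reversal is used for additive controls in \cite{DGL,Lau}. Small resonant potentials move mass between Fourier modes of a linear equation in \cite{Cha}. Multiphase expansions in the Wiener algebra are developed in \cite{CDS}. Polynomial bounds on Sobolev norms go back to Bourgain \cite{Bou96}, and we follow the modified energy method of \cite{PTV}. The local step in Theorem~\ref{T:4.3} is adapted from \cite{BL,N2}.

\subsection*{From additive forces to weak bilinear controls}

\emph{Step 1. Weak additive forces.}
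If an arbitrary additive force were available, we could damp $\psi_0$ almost to zero at a small rate $\gamma$, and then reach $\psi_1$ along a reversed damped trajectory. We replace this force by a sum $\sum_S\zeta_S(t)r_S(x)$ with fixed profiles. Each profile acts on a set $S$ of Fourier modes, which are distinguished by their time frequencies. Since a circle contains few lattice points, it is enough for the force to be small in $H^{1+\nu}$, with $\nu>0$ as small as we like. The possible growth of this norm during a time of order $\gamma^{-1}$ is then outweighed by the factor $\gamma$.

\medskip\noindent
\emph{Step 2. A reservoir.}
A real potential conserves mass, so the mass removed by damping must be stored. We look for solutions of the form
$$
\psi\approx b(t,x)+\sum_jh_j(t)e^{i(N_j\cdot x-|N_j|^2t)},\qquad |N_j|\gg1.
$$
A potential $2\Real\big(w(t)q(x)e^{i(N_j\cdot x-|N_j|^2t)}\big)$ acts on $b$ as the additive force $\bar wh_j\bar q$. Other resonant terms exchange mass between the waves. We fill this reservoir, steer $b$ as in Step~1, and empty the reservoir.

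\medskip\noindent
\emph{Step 3. Two fixed potentials.}
We add all the spatial factors into one complex potential, and all the time factors into one complex control. For suitable $N_j$, the unwanted products are non-resonant. The sum of the spatial factors can be made small in the uniform norm, so it can be added to any smooth potential. Baire's theorem completes the proof.

\medskip
Section~\ref{S:1} collects estimates for solutions, which are proved in the Appendix. Sections~\ref{S:2}, \ref{S:3}, and~\ref{S:4} carry out the three steps.

\section{Preliminaries}\label{S:1}

From now on, $d\le2$ and $\kappa>0$. We identify the potentials with $Q=Q_1+iQ_2$ and the control with $u=u_1-iu_2$, so that the control term is $\Real(uQ)\psi$. Integrals without limits are over $\T^d$. We set $\jb k=(1+|k|^2)^{1/2}$ and $\|\psi\|_s^2=\sum\jb k^{2s}|\hat\psi(k)|^2$. Constants may always depend on $p,\kappa,V$.

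\subsection{Well-posedness and stability}

The spaces $H^s$, $s>1$, are algebras embedded in the Wiener algebra $W$, whose norm is $\|\psi\|_W=\sum|\hat\psi(k)|$. We use the standard local theory, in these algebras, of Schr\"odinger equations with polynomial nonlinearities and coefficients that are smooth in $x$. Solutions depend smoothly on the initial state and on controls in $L^1$. Higher Sobolev norms stay bounded on bounded time intervals as long as the uniform norm does.

When $Q$ is only continuous, a \emph{solution} of \eqref{E:0.1} is a distributional solution in $L^\infty(0,T;H^2)\cap C([0,T];L^2)$. It is continuous in $H^s$ for $s<2$, and it is unique by Gronwall's inequality in $L^2$.

\begin{lemma}\label{L:1.1}
Let $Q^*$ be smooth, $1<s<2$, and $T,R,\e>0$. There is $\eta>0$ with the following property. Let $\psi^*$ be a solution on $[0,T]$ with potential $Q^*$ and control $u$ such that
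$$
\|\psi^*(0)\|_2+\|u\|_{C^1}+\|\psi^*\|_{L^\infty([0,T]\times\T^d)}\le R.
$$
If $Q$ is continuous and $\|Q-Q^*\|_{L^\infty}<\eta$, then the solution $\psi$ with potential $Q$ and the same initial state and control exists on $[0,T]$, and $\|\psi(T)-\psi^*(T)\|_s<\e$.
\end{lemma}

\subsection{The averaged nonlinearity}

Let $F(z)=\kappa|z|^{2p}z$. Given a summable family $\mu=(\mu_j)$ of nonnegative numbers, set $Z=\sum\mu_je^{i\vartheta_j}$, where the angles $\vartheta_j$ are independent and uniformly distributed. The binomial formula gives $\mathbb E\,F(b+Z)=f(|b|^2,\mu)b$, where
\begin{equation}\label{E:1.1}
f(\rho,\mu)=\sum_{l=0}^pf_l(\mu)\rho^l,\qquad
f_l(\mu)=\kappa\binom{p+1}{l+1}\binom pl\,\mathbb E|Z|^{2(p-l)}.
\end{equation}
Each $f_l$ is a nonnegative continuous polynomial on $\ell^1$, homogeneous of degree $2(p-l)$ and even in each $\mu_j$. Moreover, $f_p=\kappa$.

\begin{lemma}\label{L:1.2}
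Let $f_p=\kappa$, and let $f_0,\dots,f_{p-1}$ be nonnegative Lipschitz functions on $\R_+$ with
$\|f_l\|_{L^\infty}+\|\dot f_l\|_{L^\infty}+\|\dot f_l\|_{L^1}\le R$.
For $\gamma\in[0,1]$ and $\|b(0)\|_2\le R$, the solution of
$$
i\partial_tb=-\Delta b+Vb+\sum_{l=0}^pf_l(t)|b|^{2l}b-i\gamma b
$$
exists for all $t\ge0$, and
$$
\|b(t)\|_1\le Ce^{-\gamma t},\qquad \|b(t)\|_2\le C(1+t)^3e^{-\gamma t},
$$
where $C$ depends on $R$ but not on $\gamma$.
\end{lemma}

\section{Control by weak additive forces}\label{S:2}

We fix
$$
\nu=\frac1{200p},\qquad \sigma=\frac\nu{16}.
$$
The letters $G$ and $K$ denote numbers in $\{1,2,4,\dots\}$.

\subsection{Construction of the profiles}

We need two results of harmonic analysis. The first is Bourgain's theorem \cite[Theorem~1]{Bou89}: for $q>2$, every set of $n$ integers has a subset $A$ with at least $c_qn^{2/q}$ elements such that
\begin{equation}\label{E:2.1}
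\Big\|\sum_{l\in A}a_le^{ilt}\Big\|_{L^q(\T)}\le C_q\|a\|_{\ell^2},\qquad a\in\C^A.
\end{equation}
The second is the Salem--Zygmund inequality \cite[Chapter~6]{Kah}: if $S\subset\{k\in\Z^d:|k|\le2K\}$, there are signs such that
$\|\sum_{k\in S}\pm e^{ik\cdot x}\|_{L^\infty}\le C(|S|\log2K)^{1/2}$.

\begin{lemma}\label{L:2.1}
For all $G,K$, the shell $\{k\in\Z^d:K\le\jb k<2K\}$ has a partition $\cS(G,K)$ into at most $CGK^\sigma$ sets $S$ with the following properties, where $\tau=2\pi/G$ and $C$ is independent of $G,K$.
\begin{itemize}
\item[(i)] The functions $e^{i|k|^2t}$, $k\in S$, are orthogonal in $L^2(0,\tau)$.
\item[(ii)] For every $y\in\C^S$, there is $\zeta\in L^\infty(0,\tau)$ such that
$$
\int_0^\tau\zeta(t)e^{i|k|^2t}\,\dd t=y_k\quad(k\in S),\qquad
\tau\|\zeta\|_{L^\infty}\le C\|y\|_{\ell^2}.
$$
\item[(iii)] For suitable signs, $r_S(x)=K^{-1-\nu}\sum_{k\in S}\pm e^{ik\cdot x}$ satisfies $\|r_S\|_{L^\infty}\le CK^{-\nu/2}$.
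\end{itemize}
\end{lemma}

\begin{proof}
By the divisor bound, $|k|^2$ takes each value at most $CK^{\sigma/2}$ times on the shell. Hence the shell splits into at most $CK^{\sigma/2}$ sets on which $k\mapsto|k|^2$ is injective. Each has at most $4K^2$ elements.

Let $1-2/q=\sigma/4$. From each of these sets, we repeatedly remove a subset whose image satisfies \eqref{E:2.1}. If $n$ elements remain, a removal lowers $n^{1-2/q}$ by at least a fixed amount, by concavity. So at most $CK^{\sigma/2}$ removals are needed. Finally, we split each subset according to the residue of $|k|^2$ modulo $G$. This gives the partition and~(i).

By \eqref{E:2.1} and H\"older's inequality, the mean of $|\sum_{k\in S}a_ke^{i|k|^2t}|$ over $(0,2\pi)$ is at least $c\|a\|_{\ell^2}$. This modulus is $\tau$-periodic. Therefore the functional $\sum a_ke^{i|k|^2t}\mapsto\sum a_ky_k$ has norm at most $C\tau^{-1}\|y\|_{\ell^2}$ on a subspace of $L^1(0,\tau)$, and the Hahn--Banach theorem gives~(ii). Since $|S|\le4K^2$, the Salem--Zygmund inequality gives~(iii).
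\end{proof}

Let $\cS(G)$ be the union of the $\cS(G,K)$ over $K$, and let $\cS$ be the disjoint union of the $\cS(G)$. For $S\in\cS(G,K)$, we write $K_S=K$ and set
\begin{equation}\label{E:2.2}
c_S=c\,G^{-2}K^{-2\sigma},\qquad \theta_S=c_S^2,\qquad
\theta_0=\Big(1-\sum_{S\in\cS}\theta_S^2\Big)^{1/2}.
\end{equation}
By Lemma~\ref{L:2.1}, we can fix $c>0$ so that $\sum_{S\in\cS}c_S\le1/2$. Then $\theta\in\ell^1(\{0\}\cup\cS)$ and $\theta_0\ge1/2$.

\subsection{Exact controllability in the unit ball}

Let us set
$$
m(b)=1-\|b\|_0^2,\qquad \cN(b)=Vb+f\big(|b|^2,\sqrt{m(b)}\,\theta\big)b.
$$
By homogeneity of the $f_l$, the map $\cN$ is a polynomial of degree $2p+1$ in $b,\bar b$. We consider the equation
\begin{equation}\label{E:2.3}
i\partial_tb=-\Delta b+\cN(b)+\sum_{S\in\cS(G)}\zeta_S(t)r_S.
\end{equation}

\begin{proposition}\label{P:2.2}
Let $b_0,b_1\in H^2$ and $m(b_0),m(b_1)>0$. There is $C>0$ such that, for every sufficiently small $\gamma>0$, one can find $G$, $T$, controls $\zeta_S\in L^\infty(0,T;\C)$, and a solution $b\in C([0,T];H^2)$ of \eqref{E:2.3} with $b(0)=b_0$, $b(T)=b_1$, and
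\begin{equation}\label{E:2.4}
G\le C\gamma^{-6p\nu},\qquad T\le C\gamma^{-1}|\log\gamma|,\qquad
\|\zeta_S\|_{L^\infty}\le C\gamma^{1-3\nu},\qquad m(b(t))\ge C^{-1}.
\end{equation}
The series over $S$ in the Duhamel formula converges in $C([0,T];H^2)$.
\end{proposition}

\begin{proof}
All constants below are independent of $\gamma$ and $G$. Let $X$ be the space $H^2$ with the norm
$$
\|b\|_X^2=\sum_k\big(\jb k^{1+\nu}+\gamma^3\jb k^2\big)^2|\hat b(k)|^2.
$$
Since $1+\nu>d/2$, we have $\|bb'\|_X\le C\|b\|_X\|b'\|_X$.

\emph{Step 1. The linear equation.}
For $\tau=2\pi/G$ and controls on $(0,\tau)$, set
$$
\cI\zeta(t)=-i\sum_{S\in\cS(G)}\int_0^t\zeta_S(t')e^{i(t-t')\Delta}r_S\,\dd t',\qquad
|\zeta|^2=\sum_{S\in\cS(G)}(1+\gamma^3K_S^{1-\nu})^2\|\zeta_S\|_{L^\infty}^2.
$$
The sets $S\in\cS(G)$ form a partition of $\Z^d$. For $k\in S$, the $k$th Fourier coefficient of $\cI\zeta(t)$ equals $K_S^{-1-\nu}\int_0^t\zeta_S(t')e^{i|k|^2t'}\dd t'$ times a factor of modulus one. By Bessel's inequality and Lemma~\ref{L:2.1}, there is $C_0\ge1$ such that
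\begin{equation}\label{E:2.5}
\sup_{t\le\tau}\|\cI\zeta(t)\|_X\le C_0\tau|\zeta|,
\end{equation}
and every $y\in X$ can be written as
\begin{equation}\label{E:2.6}
y=\cI\zeta(\tau)\quad\text{with}\quad\tau|\zeta|\le C_0\|y\|_X.
\end{equation}

\emph{Step 2. A reference path.}
Let $\beta^0,\beta^1$ solve $i\partial_t\beta=-\Delta\beta+\cN(\beta)-i\gamma\beta$ with initial states $b_0$ and $\bar b_1$. Since $m(\beta^j(t))=1-e^{-2\gamma t}\|b_j\|_0^2$, Lemma~\ref{L:1.2} applies with $R$ independent of $\gamma$. Interpolation gives $\|\beta^j(t)\|_{1+\nu}\le C(1+t)^{3\nu}e^{-\gamma t}$, whence
$$
\|\beta^j(t)\|_X\le Me^{-\gamma t/2},\qquad M=C\gamma^{-3\nu}\ge1.
$$
On the ball of radius $2M$ in $X$, the map $\cN$ has Lipschitz constant at most $L=CM^{2p}$. We choose the smallest $G$ such that $\tau L\le(2C_0)^{-2}$, and then the smallest $T\in2\tau\mathbb N$ such that $e^{-\gamma T/4}\le\gamma\tau$. The first two bounds in \eqref{E:2.4} follow. Set
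$$
\beta(t)=\beta^0(t)\quad(0\le t<T/2),\qquad
\beta(t)=\overline{\beta^1(T-t)}\quad(T/2\le t\le T).
$$
This path goes from $b_0$ to $b_1$. It solves \eqref{E:2.3} with the force replaced by $\mp i\gamma\beta$, except for a jump at $T/2$ of norm at most $\eta:=2\gamma\tau M$.

\emph{Step 3. Following the path.}
We steer $\beta(j\tau)$ exactly to $y=\beta((j+1)\tau)$ in time $\tau$. Shift the time interval to $[0,\tau]$, and let $b[\zeta]$ be the solution of \eqref{E:2.3} starting from $\beta(j\tau)$. For small $\gamma$ and $\tau|\zeta|\le6C_0\eta$, the Duhamel formula and \eqref{E:2.5} show that $b[\zeta]$ exists on $[0,\tau]$ and
\begin{equation}\label{E:2.7}
\sup_{t<\tau}\|b[\zeta](t)-\beta(j\tau+t)\|_X\le2\eta+2C_0\tau|\zeta|\le C\eta<M.
\end{equation}
For two such controls, $\sup_t\|b[\zeta]-b[\zeta']\|_X\le2C_0\tau|\zeta-\zeta'|$. Consequently,
$$
\big\|b[\zeta](\tau)-b[\zeta'](\tau)-\cI(\zeta-\zeta')(\tau)\big\|_X
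\le\frac{\tau|\zeta-\zeta'|}{2C_0}.
$$
Let $\zeta^0=0$. Given $\zeta^n$, we obtain $\zeta^{n+1}-\zeta^n$ by applying \eqref{E:2.6} to $y_n=y-b[\zeta^n](\tau)$. Then $\|y_0\|_X\le3\eta$ and $\|y_{n+1}\|_X\le\|y_n\|_X/2$. The iterates therefore stay in the ball $\tau|\zeta|\le6C_0\eta$ and converge to a control with $b[\zeta](\tau)=y$ and $|\zeta|\le12C_0\gamma M$.

Concatenating these controls gives the third bound in \eqref{E:2.4}. The fourth follows from \eqref{E:2.7}, because $\eta\to0$ as $\gamma\to0$. The last assertion follows from \eqref{E:2.5}.
\end{proof}

\section{The reservoir system}\label{S:3}

\subsection{Formulation of the result}

Let us fix $a\in(0,1)$ and $k_0\in\Z^d$, and define
\begin{equation}\label{E:3.1}
q_0=ae^{-ik_0\cdot x},\qquad q_S=ac_SK_S^{\nu/2}\,\bar r_S,
\qquad\text{so that}\quad\|q_S\|_{L^\infty}\le Cac_S.
\end{equation}
Let $\cS'\subset\cS$ be finite and $J=\{0\}\cup\cS'$. For $h\in\C^J$, we write $|h|=(|h_j|)_{j\in J}$. Expanding the powers, we see that the coefficient of $e^{i\vartheta_j}$ in $F(b+\sum_lh_le^{i\vartheta_l})$ has the form $\tilde f_j(|b|^2,|h|)h_j$, where $\tilde f_j$ is a real polynomial in $|b|^2$ and the $|h_l|^2$. We set $\Omega_j=\int(V+\tilde f_j(|b|^2,|h|))$. The \emph{reservoir system} is
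\begin{equation}\label{E:3.2}
\begin{aligned}
i\partial_tb&=-\Delta b+Vb+f(|b|^2,|h|)b+\sum_{j\in J}\bar w_jh_j\bar q_j,\\
i\dot h_S&=\Omega_Sh_S+w_S\int q_Sb+ac_Sv_Sh_0,\qquad S\in\cS',\\
i\dot h_0&=\Omega_0h_0+w_0\int q_0b+\sum_{S\in\cS'}ac_S\bar v_Sh_S.
\end{aligned}
\end{equation}
It conserves $\|b\|_0^2+\sum|h_j|^2$. Its control is $\bw=(w,v)$, with values in $\C^J\times\C^{\cS'}$. The cost $\cC(\bw)$ is computed with the norm $|\bw|=\sum|w_j|+\sum|v_S|$.

\begin{proposition}\label{P:3.1}
Let $1<s<2$ and $\e>0$, and let $\psi_*,\psi_1\in H^2\cap\bS$ have nonzero Fourier coefficients at $k_0$. There are a finite set $\cS'$, numbers $T,C>0$, a finite-dimensional real space $\cE$ of smooth controls compactly supported in $(0,T)$, and an open neighborhood $\cU$ of $\psi_*$ in $H^s$ with the following property. For each $\psi_0\in\cU$, there is $\bw\in\cE$ such that the solution of \eqref{E:3.2} starting from $(\psi_0,0)$ is bounded by $C$ in $H^s\times\C^J$ on $[0,T]$, and
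$$
\cC(\bw)<\e,\qquad h(T)=0,\qquad\|b(T)-\psi_1\|_s<\e.
$$
Moreover, the derivative at $\bw$ of $h(T)$ with respect to the control in $\cE$ has a right inverse of norm at most $C$.
\end{proposition}

\subsection{Proof of Proposition~\ref{P:3.1}}

Steps~1--4 construct a bounded measurable control for $\psi_0=\psi_*$.

\emph{Step 1. The first and last time intervals.}
On these intervals, only $w_0$ is used and all the $h_S$ vanish. Nothing in this step depends on $\cS'$.

Starting from $(\psi_*,0)$, we have $i\dot h_0(0)=aw_0\hat\psi_*(k_0)$. Hence a small constant control of cost less than $\e/4$, applied for a short time, leads to a state $(b_-,h_0)$ with $|h_0|^2=m(b_-)>0$.

We next explain how to empty $h_0$. Choose $t_0>0$ so small that, on $[0,t_0]$, the uncontrolled solution starting from $\psi_1$ stays within $\e/2$ of $\psi_1$ in $H^2$ and has a nonzero coefficient at $k_0$. Let $\chi\ge0$ be smooth, equal to one near $0$ and to zero near $t_0$. Given $h_0(0)=z$, the last equation in \eqref{E:3.2} is satisfied by
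$$
h_0=z\chi e^{-i\int_0^t\Omega_0},\qquad
w_0=\frac{iz\dot\chi}{a\hat b(k_0)}e^{-i\int_0^t\Omega_0}.
$$
The first equation becomes
$$
i\partial_tb=-\Delta b+Vb+f(|b|^2,|z|\chi)b
-i|z|^2\chi\dot\chi\,e^{ik_0\cdot x}\big/\,\overline{\hat b(k_0)}.
$$
For small $z$, this is a small perturbation of the uncontrolled equation near the above solution. So there is $\e_1>0$ with the following property: if $\|b(0)-\psi_1\|_2<\e_1$ and $|z|^2=m(b(0))$, then $\hat b(k_0)$ does not vanish, $h(t_0)=0$, $\|b(t_0)-\psi_1\|_2<\e$, and the cost is less than $\e/4$. We fix a multiple $b_+$ of $\psi_1$ with $m(b_+)>0$ and $\|b_+-\psi_1\|_2<\e_1$.

\emph{Step 2. A path from $b_-$ to a neighborhood of $b_+$.}
Consider three consecutive intervals, the first and third of length $T_1$. Let $\phi(t)$ increase linearly from $0$ to $1$ on the first, equal $1$ on the second, and decrease linearly to $0$ on the third. For any $\cS'\subset\cS$, set
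$$
\theta'_S(t)=\phi(t)\theta_S\quad(S\in\cS'),\qquad
\theta'_0(t)=\Big(1-\sum_{S\in\cS'}\theta'_S(t)^2\Big)^{1/2}\ge\frac12,
$$
with all other components zero, and consider
\begin{equation}\label{E:3.3}
i\partial_tb=-\Delta b+Vb+f\big(|b|^2,\sqrt{m(b)}\,\theta'(t)\big)b+\sum_{S\in\cS'}\zeta_Sr_S.
\end{equation}

First let $\cS'=\cS$. On the outer intervals, we take $\zeta=0$, so that $m(b)$ is constant. Using Lemma~\ref{L:1.2} with $\gamma=0$, we solve forward from $b_-$ on the first interval and, after complex conjugation, backward from $b_+$ on the third. This gives two states $b_0,b_1$. On the middle interval, we connect them by Proposition~\ref{P:2.2}, setting $\zeta_S=0$ for $S\notin\cS(G)$.

Now let $\cS'$ increase to $\cS$ through finite sets. Then $\theta'$ converges in $\ell^1$, uniformly in time, and the Duhamel term of the force converges in $H^2$, also uniformly in time. So, for a sufficiently large finite $\cS'$, the solution of \eqref{E:3.3} starting from $b_-$ exists on the three intervals and ends within $\e_1$ of $\psi_1$ in $H^2$. It satisfies $m(b)\ge(2C)^{-1}$, with $C$ as in \eqref{E:2.4}. The parameters will be chosen in the order $T_1$, $\gamma$, $\cS'$.

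\emph{Step 3. Lifting the path.}
Let $m=m(b(t))$ and $\mu_j=\sqrt m\,\theta'_j$. We seek $h$ with $|h_j|=\mu_j$, so the $\Omega_j$ are known functions of time. Set $w_0=0$, $E_S=e^{-i\int^t\Omega_S}$, and
$$
h_S=\mu_SE_S,\qquad
w_S=\frac{\bar\zeta_S}{ac_SK_S^{\nu/2}\bar h_S},\qquad
y_S=i\dot\mu_SE_S-w_S\int q_Sb,\qquad
v_S=\frac{y_S}{ac_Sh_0},
$$
where $w_S=0$ on the outer intervals. Then $\bar w_Sh_S\bar q_S=\zeta_Sr_S$, and the equations for the $h_S$ hold. We define $h_0$ by the remaining equation
$$
i\dot h_0=\Omega_0h_0+\bar h_0^{-1}\sum_S\bar y_Sh_S,
$$
with the initial value obtained in Step~1. Since $\dot m=-2\Imag\sum_S\zeta_S\int r_S\bar b$, we find
$$
\frac{\dd}{\dd t}|h_0|^2=2\Imag\sum_S\bar y_Sh_S
=-\frac{\dd}{\dd t}\sum_S\mu_S^2+\dot m=\frac{\dd}{\dd t}\mu_0^2.
$$
Thus $h_0$ exists on the three intervals, $|h_0|=\mu_0>0$, and $(b,h)$ solves \eqref{E:3.2}. At the end, all the $h_S$ vanish and $h_0\ne0$. We then append the last interval from Step~1.

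\emph{Step 4. The cost.}
On the outer intervals of Step~2, we have $|v_S|\le2c_S/(aT_1)$, so $|\bw|\le(aT_1)^{-1}$. We fix $T_1$ so large that these two intervals together cost less than $\e/4$. This fixes $b_0$ and $b_1$.

On the middle interval, \eqref{E:2.2}, \eqref{E:2.4}, \eqref{E:3.1}, and Lemma~\ref{L:2.1} give
\begin{align*}
\sum_S|w_S|&\le C\gamma^{1-3\nu}\sum_{S\in\cS(G)}c_S^{-3}K_S^{-\nu/2}
\le C\gamma^{1-3\nu}G^7\sum_KK^{7\sigma-\nu/2},\\
|\dot m|&\le C\gamma^{1-3\nu}G\sum_KK^{\sigma-\nu/2},\qquad
|v_S|\le C\big(c_S|\dot m|+|w_S|\big).
\end{align*}
The constants are independent of $\gamma$ and $\cS'$, and the dyadic sums converge because $7\sigma<\nu/2$. Hence
$$
|\bw|\le C\gamma^{1-(42p+3)\nu}\le C\gamma^{3/4}.
$$
By \eqref{E:2.4}, the middle interval costs at most $C\gamma^{1/4}|\log\gamma|^{1/2}$. We fix $\gamma$ so that this is less than $\e/4$, and then fix $\cS'$. The resulting control $\bw_*$, on a total interval $[0,T]$, satisfies $\cC(\bw_*)<\e$.

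\emph{Step 5. Nearby initial states.}
We linearize \eqref{E:3.2} on the last interval, where $h_S=w_S=v_S=0$ for all $S$. A variation $\delta v_S$ affects only $h_S$, through
$$
i\,\delta\dot h_S=\Omega_S\,\delta h_S+ac_Sh_0\,\delta v_S,
$$
and $h_0\ne0$ at the beginning of this interval. Near $T$, where $h$ and $\bw_*$ vanish, a variation $\delta w_0$ affects only $h_0$, through the source $a\hat b(k_0)\delta w_0$. So there is a real space $\cE_0$ of smooth compactly supported variations that the derivative of $h(T)$ maps isomorphically onto $\C^J$.

Near $(\psi_*,\bw_*)$, the solution is a $C^1$ function of $(\psi_0,\bw)\in H^s\times L^1$. By the implicit function theorem, for $(\psi_0,\bw')$ close to this point, a small correction of $\bw'$ in $\cE_0$ restores $h(T)=0$. We take for $\bw'$ a smooth compactly supported approximation of $\bw_*$, obtained by truncation and convolution. These operations do not increase the cost. The proposition follows with $\cE=\cE_0+\R\bw'$ and a sufficiently small $\cU$. \qed

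\section{Controllability with weak fields}\label{S:4}

The Main Theorem will follow from the next result.

\begin{theorem}\label{T:4.1}
Let $1<s<2$, $R,\e>0$, $k_0\in\Z^d$, and let $\psi_1\in H^2\cap\bS$ satisfy $\hat\psi_1(k_0)\ne0$. Set
$$
\cK=\{\psi_0\in\bS:\ \|\psi_0\|_2\le R,\ |\hat\psi_0(k_0)|\ge1/R\}.
$$
For all $Q$ in an open dense subset of $C(\T^d;\C)$, every $\psi_0\in\cK$ can be steered within $\e$ of $\psi_1$ in $L^\infty$ by a smooth compactly supported control of cost less than $\e$. If $\|\psi_0\|_{12}\le R$, the same is true with $H^s$ in place of $L^\infty$.
\end{theorem}

\begin{proof}[Proof of the Main Theorem]
Choose a countable dense subset of $H^2\cap\bS$ consisting of functions with no vanishing Fourier coefficient. It is also dense in $C(\T^d)\cap\bS$ and in $H^s\cap\bS$ for $1<s<2$. Let $\cG$ be the intersection of the open dense sets in Theorem~\ref{T:4.1} over these targets, all $k_0\in\Z^d$, and $(s,R,\e)=(2-1/n,n,1/n)$, $n\ge2$. Baire's theorem shows that $\cG$ is dense. Every $\psi_0\in H^2\cap\bS$ belongs to $\cK$ for some $k_0$ and all large $n$, so (i) and (ii) follow.
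\end{proof}

\subsection{Proof of Theorem~\ref{T:4.1}}

Let $\cS''\subset\cS$ be finite and $J=\{0\}\cup\cS''$, and denote by $(e_j)$ the standard basis of $\Z^J$. For $n,n'\in\Z^J$ and $\omega\in(\R^d)^J$, set
$$
D_{n,n'}(\omega)=\sum_jn'_j|\omega_j|^2-\Big|\sum_jn_j\omega_j\Big|^2.
$$
This polynomial vanishes identically if and only if $(n,n')=(le_j,l^2e_j)$ for some $j\in J$ and $l\in\Z$. We call such pairs \emph{resonant}. For almost every $\omega$, there is $c>0$ such that
\begin{equation}\label{E:4.1}
D_{n,n'}(\omega)\ne0\ \text{ for all non-resonant pairs},\qquad
|\omega_j\cdot k|\ge c|k|^{-2}\ \text{ for } j\in J,\ k\in\Z^d\setminus\{0\}.
\end{equation}
We fix such an $\omega$. For $\lambda\ge1$, let $N_j\in\Z^d$ be the componentwise integer part of $\lambda\omega_j$. Given a smooth $Q^0$, we define
\begin{equation}\label{E:4.2}
Q^\lambda=Q^0+\sum_{j\in J}q_je^{iN_j\cdot x}+\sum_{S\in\cS''}ac_Se^{i(N_S-N_0)\cdot x}.
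\end{equation}
By \eqref{E:3.1}, with $C$ depending only on $p$,
\begin{equation}\label{E:4.3}
\|Q^\lambda-Q^0\|_{L^\infty}\le Ca.
\end{equation}

\begin{lemma}\label{L:4.2}
Let $\cS'$, $T$, and $\cU$ be given by Proposition~\ref{P:3.1}, and let $\cS''\supset\cS'$. There is $C_*>0$ with the following property. For every $R'>0$, all $\lambda\ge\lambda_0(R')$, and every $\psi_0\in\cU$ with $\|\psi_0\|_{12}\le R'$, there is $u\in C_c^\infty((0,T);\C)$ such that the solution of \eqref{E:0.1} with potential $Q^\lambda$ and initial state $\psi_0$ exists on $[0,T]$, and
$$
\cC(u)<3\e,\qquad\|u\|_{C^1}\le C_*\lambda^2,\qquad
\sup_{t\le T}\|\psi(t)\|_W\le C_*,\qquad\|\psi(T)-\psi_1\|_s<2\e.
$$
\end{lemma}

We postpone the proof to Section~\ref{SS:4.2}.

\begin{proof}[Proof of Theorem~\ref{T:4.1}]
Fix a smooth $Q^0$, a number $a\in(0,1)$, and a small $\e'\in(0,1)$. The set $\cK$ is compact in $H^s$. We cover it by finitely many neighborhoods $\cU_i$ from Proposition~\ref{P:3.1}, applied with $\e'$, and let $\cS''$ be the union of the corresponding sets $\cS'$.

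The norm $\|Q^\lambda\|_W$ is now bounded independently of $\lambda$. Gronwall's inequality in $W$ gives $\eta>0$, independent of $\lambda$ and $R'$, with the following property. If the initial state of a solution in Lemma~\ref{L:4.2} is changed by at most $\eta$ in $H^s$ and the control is kept, then the new solution exists on the same interval and differs from the old one by at most $\e'$ in $W$.

By Fourier truncation, there is $R'\ge R$ such that every $\psi_0\in\cK$ is within $\eta$ in $H^s$ of some $\psi_0'\in\bigcup\cU_i$ with $\|\psi_0'\|_{12}\le R'$. If $\|\psi_0\|_{12}\le R$, we take $\psi_0'=\psi_0$. We fix $\lambda$ large enough for all the $\cU_i$, and apply to $\psi_0$ the control that Lemma~\ref{L:4.2} gives for $\psi_0'$. For sufficiently small $\e'$, this proves the conclusions of the theorem for $Q=Q^\lambda$, with $\e/2$ in place of $\e$.

Only finitely many times $T$ occur, and the hypotheses of Lemma~\ref{L:1.1} hold uniformly in $\psi_0\in\cK$. The conclusions therefore hold, with $\e$, in an open ball around $Q^\lambda$. Since $Q^0$ and $a$ are arbitrary, \eqref{E:4.3} shows that the union of these balls is dense.
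\end{proof}

\subsection{Construction of oscillating solutions}\label{SS:4.2}

Here we prove Lemma~\ref{L:4.2}. Let $(b,h,\bw)$ be given by Proposition~\ref{P:3.1}. We extend it to a solution of \eqref{E:3.2} for $\cS''$ by setting $h_S=w_S=v_S=0$ for $S\notin\cS'$. All estimates below are uniform in $\lambda$ and in $\psi_0\in\cU$ with $\|\psi_0\|_{12}\le R'$. The controls form a bounded subset of $\cE$, so $\partial_t^l(b,h)$ is bounded in $H^{12-2l}\times\C^J$ for $l\le4$.

We use the Banach algebra with norm
$$
\|\psi\|_{W_\lambda}=\sum_k(1+|k|/\lambda)^2|\hat\psi(k)|,
$$
on which $e^{it\Delta}$ is an isometry. With $N(n)=\sum n_jN_j$, we have
\begin{equation}\label{E:4.4}
\|\psi\|_s\le\lambda^s\|\psi\|_{W_\lambda},\qquad
\|Ae^{iN(n)\cdot x}\|_{W_\lambda}\le C_n\|A\|_4.
\end{equation}

\emph{Step 1. Resonant terms.}
Let $\Theta_j=N_j\cdot x-|N_j|^2t$ and $\be_{n,n'}=\exp\big(iN(n)\cdot x-it\sum n'_j|N_j|^2\big)$. Then
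\begin{equation}\label{E:4.5}
(i\partial_t+\Delta)(A\be_{n,n'})
=\be_{n,n'}\big(D_{n,n'}(N)+2iN(n)\cdot\nabla+i\partial_t+\Delta\big)A.
\end{equation}
For functions $B,H_j$ of $(t,x)$ and a control $\bw'=(w',v')$, set
$$
\Psi=B+\sum_jH_je^{i\Theta_j},\qquad
u=2\sum_jw'_je^{-i|N_j|^2t}+2\sum_Sv'_Se^{-i(|N_S|^2-|N_0|^2)t}.
$$
Multiplying out, we obtain a finite sum
\begin{equation}\label{E:4.6}
\big(V+\kappa|\Psi|^{2p}+\Real(uQ^\lambda)\big)\Psi=\sum_{n,n'}A_{n,n'}\be_{n,n'}.
\end{equation}
The amplitudes are polynomials in $B,H,\bw'$ and their conjugates, with smooth coefficients independent of $\lambda$.

The terms of $Q^\lambda$ are labeled by the vectors $\alpha\in\{0,e_j,e_S-e_0\}$, and those of $u$ by the nonzero vectors $\alpha'$ in the same set. The product of two such terms contributes to \eqref{E:4.6} only at pairs with $n'-n=\pm(\alpha'-\alpha)$. The labels are pairwise distinct modulo $2\Z^J$, whereas a resonant pair has $n'-n=(l^2-l)e_j\in2\Z^J$. So resonant contributions require $\alpha=\alpha'$, and hence $n=n'$. The terms coming from $V$ and the nonlinearity also have $n=n'$. Therefore the only resonant harmonics in \eqref{E:4.6} are $1$ and the $e^{i\Theta_j}$. Their amplitudes are
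\begin{align*}
\cF&=\big(V+f(|B|^2,|H|)\big)B+\sum_j\bar w'_jH_j\bar q_j,\\
\cF_S&=\big(V+\tilde f_S(|B|^2,|H|)\big)H_S+w'_Sq_SB+ac_Sv'_SH_0,\\
\cF_0&=\big(V+\tilde f_0(|B|^2,|H|)\big)H_0+w'_0q_0B+\sum_Sac_S\bar v'_SH_S.
\end{align*}

\emph{Step 2. Equations for the amplitudes.}
We take
$$
B=b+\lambda^{-1}b^1,\qquad H_j=h_j+\lambda^{-1}(h_j^1+g_j^1),\qquad
\bw'=\bw+\lambda^{-1}\bw^1,
$$
where $h_j^1$ depends only on $t$ and $g_j^1$ has zero mean in $x$. Write $\cF=\cF^{(0)}+\lambda^{-1}\cF^{(1)}+O(\lambda^{-2})$, and similarly for $\cF_j$. Let $L_j=i\partial_t+\Delta+2i(N_j-\lambda\omega_j)\cdot\nabla$. With further unknowns $g_j^2$ of zero mean, we require
\begin{align}
(i\partial_t+\Delta)b&=\cF^{(0)},&
i\dot h_j+2i\omega_j\cdot\nabla g_j^1&=\cF_j^{(0)},\label{E:4.7}\\
(i\partial_t+\Delta)b^1&=\cF^{(1)},&
i\dot h_j^1+L_jg_j^1+2i\omega_j\cdot\nabla g_j^2&=\cF_j^{(1)}.\label{E:4.8}
\end{align}

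The first equation in \eqref{E:4.7} and the spatial mean of the second are exactly \eqref{E:3.2}. By \eqref{E:4.1}, the operator $\omega_j\cdot\nabla$ can be inverted on functions of zero mean with a loss of two derivatives. This determines $g_j^1$. It vanishes at $t=0$ and $t=T$, because $h$ and $\bw$ vanish there.

The first equation in \eqref{E:4.8} and the mean of the second form the linearization of \eqref{E:3.2}, with state $(b^1,h^1)$, control $\bw^1$, and a source determined by $g^1$. We solve this system with zero initial data. For $S\notin\cS'$, we take $w_S^1=v_S^1=0$, and then $g_S^1=h_S^1=0$. By the last assertion of Proposition~\ref{P:3.1}, we can choose a bounded $\bw^1\in\cE$ such that $h^1(T)=0$. The remaining part of \eqref{E:4.8} determines $g_j^2$.

The functions $\partial_t^lg_j^1$ and $\partial_t^lb^1$ are bounded in $H^{10-2l}$ for $l\le3$. Hence $\partial_t^lg_j^2$ is bounded in $H^{6-2l}$ for $l\le1$, and $L_jg_j^2$ is bounded in $H^4$.

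\emph{Step 3. The error.}
For each non-resonant pair in \eqref{E:4.6}, condition \eqref{E:4.1} gives $|D_{n,n'}(N)|\ge c\lambda^2$ for large $\lambda$. Define
$$
\psi_a=\Psi+\lambda^{-2}\sum_jg_j^2e^{i\Theta_j}
+\sum_{\text{non-resonant}}\left(\frac{A_{n,n'}}{D_{n,n'}(N)}
-\frac{2iN(n)\cdot\nabla A_{n,n'}}{D_{n,n'}(N)^2}\right)\be_{n,n'}.
$$
By \eqref{E:4.4}, the functions $\Psi$ and $uQ^\lambda$ are bounded in $W_\lambda$, and $\psi_a-\Psi=O(\lambda^{-2})$ in this space. By \eqref{E:4.5}, the operator $i\partial_t+\Delta$ maps each term of the last sum to $A_{n,n'}\be_{n,n'}+O(\lambda^{-2})$. Together with \eqref{E:4.7} and \eqref{E:4.8}, this shows that $\psi_a$ solves \eqref{E:0.1} up to $O(\lambda^{-2})$ in $C([0,T];W_\lambda)$. In $W_\lambda$, we also have
$$
\psi_a(0)=\psi_0+O(\lambda^{-2}),\qquad
\psi_a(T)=b(T)+\lambda^{-1}b^1(T)+O(\lambda^{-2}).
$$
By the Duhamel formula and Gronwall's inequality, for large $\lambda$ the exact solution exists on $[0,T]$ and differs from $\psi_a$ by $O(\lambda^{-2})$ in $W_\lambda$. Using \eqref{E:4.4}, we conclude that
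$$
\|\psi(T)-b(T)\|_s=O(\lambda^{s-2}),\qquad
\|\psi\|_W\le\|b\|_W+\sum_j|h_j|+O(\lambda^{-1}),\qquad
\cC(u)\le2\cC(\bw)+O(\lambda^{-1}).
$$
The bound on $\|u\|_{C^1}$ follows from the formula for $u$. Taking $\lambda_0(R')$ large proves the lemma. \qed

\subsection{Exact controllability on the circle}

Let $d=1$ and $V=0$. We replace the control term in \eqref{E:0.1} by $\sum_{j=1}^5u_jQ_j\psi$, with real $u_j$ and
$$
Q_3+iQ_4=P:=\sum_{n\ge1}n^{-3/2}e^{inx},\qquad Q_5=1.
$$

\begin{theorem}\label{T:4.3}
Let $(Q_1,Q_2)\in\cG$. For any $\psi_0,\psi_1\in H^{12}\cap\bS$ and $\delta>0$, there are $T>0$, a control with $\|u\|_{L^2(0,T;\R^5)}<\delta$, and a distributional solution $\psi\in C([0,T];H^{3/2})$ such that $\psi(0)=\psi_0$ and $\psi(T)=\psi_1$.
\end{theorem}

\begin{proof}
We first transfer the local argument of \cite{BL,N2} to $H^{3/2}$. The map $v\mapsto(v-v(0))P$ is bounded in this space. Indeed, its $n$th Fourier coefficient is $\sum_l(\hat P(n-l)-\hat P(n))\hat v(l)$. After multiplication by $\jb n^{3/2}$, the terms with $|l|\le|n|/2$ contribute at most $C\jb n^{-1}\log(2+|n|)\|v\|_{3/2}$. The others contribute at most
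$$
C\sum_l|\hat P(n-l)|\jb l^{3/2}|\hat v(l)|+C\jb n^{-1}\|v\|_{3/2}.
$$
Both sequences are bounded in $\ell^2$ by $C\|v\|_{3/2}$. Furthermore, Bessel's inequality gives
$$
\Big\|\int_0^tg(t')e^{-it'\Delta}P\,\dd t'\Big\|_{3/2}\le C\|g\|_{L^2(0,t)},\qquad t\le2\pi.
$$
The same estimates hold for $\bar P$. Thus, for $u_1=u_2=0$, the Duhamel integral of the control term is a bounded bilinear map $L^2\times C([0,2\pi];H^{3/2})\to C([0,2\pi];H^{3/2})$. It follows that, near the trajectory $e^{-i\kappa t}$, the solution exists on $[0,2\pi]$ and is a $C^1$ function of the initial state and the control.

Write the linearized solution as $e^{-i\kappa t}(\xi+i\eta)$ with real $\xi,\eta$, and let $z=(u_3-iu_4)/2$. For $n\ge1$, the Fourier coefficients satisfy
$$
\dot\xi_n=n^2\eta_n,\qquad\dot\eta_n=-(n^2+2p\kappa)\xi_n-n^{-3/2}z.
$$
With $\lambda_n=n(n^2+2p\kappa)^{1/2}$, the variables $y_n^\pm=\eta_n\pm i\lambda_nn^{-2}\xi_n$ solve $\dot y_n^\pm=\pm i\lambda_ny_n^\pm-n^{-3/2}z$. The numbers $\pm\lambda_n$ are separated by at least $2$. By Ingham's inequality \cite{Ing}, every $\ell^2$ sequence is the sequence of moments of some $z\in L^2(0,2\pi)$ at these frequencies. The zero mode is controlled by $u_5$. So the derivative of the final state with respect to the control maps onto the tangent space of $H^{3/2}\cap\bS$. By the implicit function theorem, any state of this manifold close enough to $1$ can be steered to any state close enough to $e^{-2\pi i\kappa}$, with $\|u\|_{L^2}<\delta/3$.

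By the Main Theorem, controls $(u_1,u_2)$ of cost less than $\delta/3$ steer $\psi_0$ close to $1$, and $\bar\psi_1$ close to $e^{2\pi i\kappa}$, in $H^{3/2}$. Conjugating the second trajectory and reversing time, we get a solution from a state near $e^{-2\pi i\kappa}$ to $\psi_1$. The local result joins the two trajectories.
\end{proof}

\appendix
\refstepcounter{section}
\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

\subsection{Proof of Lemma~\ref{L:1.1}}

Let $\eta\le1$, and suppose first that $Q$ is smooth. As long as $\|\psi\|_{L^\infty}\le R+1$, differentiating the equation in time gives
$$
\frac{\dd}{\dd t}\|\partial_t\psi\|_0\le C\|\partial_t\psi\|_0+C.
$$
The equation then yields $\|\psi\|_2\le C$, and the same bound holds for $\psi^*$. The $L^2$ estimate for the difference gives $\|\psi-\psi^*\|_0\le C\eta$. These constants involve $Q$ only through $\|Q\|_{L^\infty}$. By interpolation, $\|\psi-\psi^*\|_s\le C\eta^{1-s/2}$. For small $\eta$, the norm $\|\psi\|_{L^\infty}$ therefore never reaches $R+1$, and the estimates hold on $[0,T]$.

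A continuous $Q$ is a uniform limit of smooth potentials. By the same estimates, the corresponding solutions are bounded in $L^\infty(0,T;H^2)$ and form a Cauchy sequence in $C([0,T];H^s)$. Their limit is the required solution. \qed

\subsection{Proof of Lemma~\ref{L:1.2}}

By the local theory, it is enough to prove the bounds a priori for smooth initial states. The function $y=e^{\gamma t}b$ has constant $L^2$ norm and solves $i\partial_ty=-\Delta y+Uy$, where
$$
U=V+g(t,\rho),\qquad\rho=|y|^2,\qquad
g(t,\rho)=\sum_{l=0}^pg_l(t)\rho^l,\qquad g_l=e^{-2l\gamma t}f_l.
$$

\emph{Step 1. The energy.}
Let $E=\int\big(|\nabla y|^2+V\rho+\sum_l\frac{g_l}{l+1}\rho^{l+1}\big)$. Since $f_l\ge0$, $f_p=\kappa>0$, and $|b|^{2l}\le1+|b|^{2p}$, we have
$$
\dot E=\sum_l\frac{\dot g_l}{l+1}\int\rho^{l+1}
\le\sum_{l<p}|\dot f_l|\int|b|^{2l}\rho
\le C\sum_{l<p}|\dot f_l|\,(E+C).
$$
Gronwall's inequality gives $\|y(t)\|_1\le C$.

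\emph{Step 2. A modified energy.}
Differentiating the equation in time, we find
$$
\frac{\dd}{\dd t}\|\partial_ty\|_0^2=2\int\partial_tU\,\Imag(y\,\partial_t\bar y)
=\int\partial_tU\,\big({-\Delta\rho}+2|\nabla y|^2+2U\rho\big).
$$
Let $Y=(\partial_\rho g)(t,\rho)$. Since $\nabla\partial_tU=\partial_t(Y\nabla\rho)$, the quantity $E_2=\|\partial_ty\|_0^2-\frac12\int Y|\nabla\rho|^2$ satisfies
\begin{equation}\label{E:A.1}
\dot E_2=\int\Big(\tfrac12\partial_tY\,|\nabla\rho|^2+2\partial_tU\,(|\nabla y|^2+U\rho)\Big).
\end{equation}
Fix $t$, and let $M=1+\sup_{[0,t]}\|y\|_2$. By Step~1 and interpolation, any fixed power of $\|y\|_{L^\infty}$ is at most $CM^\alpha$, where $\alpha=1/18$. Thus, on $[0,t]$,
$$
\|y\|_2^2\le C(E_2+CM^\alpha),\qquad
|\dot E_2|\le CM^{1+\alpha}\big(1+\|\nabla y\|_{L^4}^2\big),\qquad
\|y\|_{5/4}+\|Uy\|_{5/4}\le CM^{1/4+\alpha},
$$
where the second bound follows from \eqref{E:A.1}.

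For $d\le2$, Bourgain's Strichartz inequality \cite{Bou93} implies $\|e^{it\Delta}v\|_{L^4([0,1]\times\T^d)}\le C\|v\|_{1/4}$. By the Duhamel formula, $\|\nabla y\|_{L^4(I\times\T^d)}\le CM^{1/4+\alpha}$ for every interval $I\subset[0,t]$ of length at most one. Integrating $\dot E_2$, we obtain
$$
M^2\le C(1+t)M^{3/2+3\alpha}=C(1+t)M^{5/3},
$$
so that $M\le C(1+t)^3$. \qed

\begin{remark}\label{R:A.1}
In the proof of the Main Theorem, the signs of $\kappa$ and of the $f_l$ matter only in Step~1 above. If $d=p=1$, then $\int\rho^2\le C\|y\|_1$. For any signs, this gives $\|y\|_1^2\le C(E+C)$ and $\dot E\le C(|\dot f_0|+\gamma e^{-2\gamma t})(E+C)$. Hence, for the cubic equation on the circle, the Main Theorem holds for every $\kappa\in\R$.
\end{remark}

\end{document}
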